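# Weak solutions for compressible multicomponent fluids below the exponent 9/5

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global finite-energy weak solutions of the three-dimensional one-velocity multicomponent system, with no-slip boundary conditions, for pressure exponents $\gamma\ge 5/3$. The previous threshold was $9/5$. No density has to dominate the others, and the pressure need not be monotone. If one species has a monotone pressure law, its exponent may be any number above $7/6$. The main tool is an interior bound on $\iint pR^{1/d}$, where $p$ is the pressure and $R$ the total density. It extends Serre's estimate for inviscid gases to viscous flows, for every $\gamma>1$.

## 1. Introduction and results

Let $\Omega\subset\mathbb R^3$ be a bounded $C^{2,\nu}$ domain, $T>0$, $Q=(0,T)\times\Omega$, $\mu>0$ and $2\mu+3\lambda\ge0$. For densities $\rho=(\rho_1,\dots,\rho_N)$, $N\ge2$, with $R=\sum_i\rho_i$, we study
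$$
\begin{gathered}
\partial_t\rho_i+\operatorname{div}(\rho_iu)=0,\\
\partial_t(Ru)+\operatorname{div}(Ru\otimes u)+\nabla P(\rho)=\mu\Delta u+(\mu+\lambda)\nabla\operatorname{div}u,\\
u|_{\partial\Omega}=0,\qquad(\rho,Ru)|_{t=0}=(\rho_0,m_0).
\end{gathered}\tag{1}
$$

### Previous results

Suppose that $P$ grows like $\sum_i\rho_i^{\gamma_i}$.

- Vasseur, Wen and Yu [VWY] treated $P=\rho_1^{\gamma_1}+\rho_2^{\gamma_2}$ with $\gamma_1>9/5$, assuming comparable densities or nearby exponents.
- Novotný and Pokorný [NP] treated general pressures and any $N$ for $\gamma_1\ge9/5$. They assume the domination condition $\rho_{0,i}\le\bar a\rho_{0,1}$, growth bounds on derivatives of $P$, and monotonicity along rays outside a bounded set.
- Wen [W] removed domination for $N=2$ and $\gamma_1,\gamma_2\ge9/5$, for power laws with additive or algebraic closure. This remains the existence theory used in current work [VZ].

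Both [NP] and [W] ask whether $9/5$ can be lowered. At this exponent Lions' estimate $R\in L^{5\gamma/3-1}$ [L] gives $R\in L^2$, which is needed to transport the mass fractions.

A single fluid does not need an $L^2$ density. There, existence is known for $\gamma>3/2$ [FNP], for $\gamma>4/3$ on the torus (Hong, Peng and Zhu [HPZ], who also state an extension to bounded domains), and for $\gamma>9/8$ on $\mathbb R^3$ (Liu and Zhang [LZ]). The density bound of [HPZ] is $R\in L^q$ for $q<\gamma+1/6$, which reaches $L^2$ only when $\gamma>11/6$. General non-monotone single-fluid pressures were treated by Bresch and Jabin [BJ] for $\gamma>9/5$, under a growth bound on $P'$.

### The main theorem

For $\xi\in[0,\infty)^N$ write $r=r(\xi)=\sum_i\xi_i$. Let $\mathcal K\subset[0,\infty)^N$ be a closed convex cone containing a vector with all components positive. The choice $\mathcal K=[0,\infty)^N$ imposes no domination. We assume:

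**(P1)** $P:\mathcal K\to[0,\infty)$ is continuous, $P(0)=0$, and for some $\gamma>1$ and $\gamma_i>0$,
$$C^{-1}W-C\le P\le C(1+W),\qquad W(\xi)=r^\gamma+\sum_i\xi_i^{\gamma_i}.$$

**(P2)** For each $s\in\mathcal K$ and each compact interval $I\subset(0,\infty)$, there is $L$ such that $t\mapsto P(ts)+Lt$ is nondecreasing on $I$.

Condition (P2) holds whenever $P$ is locally Lipschitz, or nondecreasing, along each open ray. Put
$$U_P(\xi)=r\int_1^rP(t\xi/r)\,t^{-2}\,dt,\qquad U_P(0)=0.$$
*Finite-energy data* satisfy $\rho_0\in\mathcal K$ a.e., $W(\rho_0)\in L^1$, and $m_0=\sqrt{R_0}\,v_0$, where $v_0\in L^2$ vanishes on $\{R_0=0\}$.

As in [NP], a *weak solution* has $\rho\in\mathcal K$ a.e., $W(\rho)+R|u|^2\in L^\infty(0,T;L^1)$ and $u\in L^2(0,T;H^1_0)$. The continuity equations hold, with their initial data, against $C^1_c([0,T)\times\overline\Omega)$, and the momentum equation against $C^1_c([0,T)\times\Omega)$. For a.e. $\tau$,
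$$
\int_\Omega\Big(\tfrac12R|u|^2+U_P(\rho)\Big)(\tau)+\int_0^\tau\!\!\int_\Omega\Big(\mu|\nabla u|^2+(\mu+\lambda)(\operatorname{div}u)^2\Big)\le\int_\Omega\Big(\tfrac12|v_0|^2+U_P(\rho_0)\Big).\tag{2}
$$

**Theorem 1.** *Assume (P1), (P2) and one of the following.*

**(A)** $\gamma\ge5/3$.

**(B)** *$\gamma>7/6$, $\gamma_1,\dots,\gamma_{N-1}\ge5/3$ and $\mathcal K=[0,\infty)^N$. The function $P_N(t)=P(0,\dots,0,t)$ is nondecreasing, and for some $c>0$ it satisfies $P_N(t)-P_N(t')\ge c(t-t')-C$ whenever $t\ge t'$.*

*Then (1) has a weak solution for all finite-energy data. It satisfies $\rho\in C_w([0,T];L^\gamma)$, $Ru\in C_w([0,T];L^{2\gamma/(\gamma+1)})$, and $P(\rho)R^{1/3}\in L^1((0,T)\times K)$ for every compact $K\subset\Omega$.*

Case (A) contains the existence statement of [NP, Theorem 1]. It lowers $9/5$ to the monatomic value $5/3$. It also removes the domination condition, the bounds on derivatives, and the monotonicity at large densities.

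For the physical models, let $\mathfrak P_i$ be continuous and strictly increasing, with $\mathfrak P_i(0)=0$ and $\mathfrak P_i(t)\asymp t^{\gamma_i}$ for large $t$. The *additive closure* is $P=\sum_i\mathfrak P_i(\rho_i)$. The *algebraic closure* is
$$\rho_i=\alpha_i\varrho_i,\qquad\sum_i\alpha_i=1,\qquad P=\mathfrak P_1(\varrho_1)=\dots=\mathfrak P_N(\varrho_N).$$
For $N=2$ this is the "real bi-fluid system" of [NP].

**Corollary 2.** *For either closure, weak solutions exist for all finite-energy data in each of these cases:*

1. *all $\gamma_i\ge5/3$;*
2. *$\gamma_1,\dots,\gamma_{N-1}\ge5/3$, $\gamma_N>7/6$, and $\mathfrak P_N$ is convex;*
3. *$\gamma_1\ge5/3$, the other $\gamma_i>0$ are arbitrary, and $\rho_{0,i}\le\bar a\rho_{0,1}$ for $i\ge2$.*

*Proof.* For $\xi\ne0$, the algebraic pressure is the unique root of $\sum_i\xi_i/\mathfrak P_i^{-1}(P)=1$. It is continuous, increases along rays, and satisfies $\max_i\mathfrak P_i(\xi_i)\le P\le\max_i\mathfrak P_i(N\xi_i)$. Thus both closures satisfy (P1) and (P2), with $P_N=\mathfrak P_N$. In cases 1 and 2 take $\gamma=\min_i\gamma_i$. In case 3 take $\gamma=\gamma_1$ and the cone $\{\xi_i\le\bar a\xi_1\}$. ∎

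Case 2 covers a stiff liquid mixed with air ($\gamma_N=7/5$), including regions of pure air. Taking $\rho_1=\dots=\rho_{N-1}=0$ gives the single-fluid no-slip problem for $\gamma>7/6$. We do not reach the whole range $\gamma>3/2$ hoped for in [NP]: mixtures whose exponents all lie in $(3/2,5/3)$ remain open.

### The pressure estimate

**Theorem 3.** *Let $d\ge1$ and $\gamma>1$, and let $K$ be a compact subset of an open set $\mathcal O\subset\mathbb R^d$. Suppose that $R\ge0$, $u$, $p$ and a matrix field $S$ satisfy, in distributions on $(0,T)\times\mathcal O$,*
$$\partial_tR+\operatorname{div}(Ru)=0,\qquad\partial_t(Ru)+\operatorname{div}(Ru\otimes u)+\nabla p=\operatorname{div}S.$$
*Suppose also that $p\ge c_0R^\gamma$ with $c_0>0$, and that*
$$\operatorname*{ess\,sup}_t\int_{\mathcal O}R(1+|u|^2)+\int_0^T\!\!\int_{\mathcal O}(p+|S|^2)\le E.$$
*Then*
$$\int_0^T\!\!\int_Kp\,R^{1/d}\le C(d,\gamma,c_0,K,\mathcal O,T,E).$$

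In particular, every finite-energy weak solution of the isentropic Navier–Stokes equations has $R\in L^{\gamma+1/d}_{\rm loc}$.

For $S=0$ the bound on $pR^{1/d}$ is due to Serre [S]. His Monge–Ampère potential has no $L^2$ Hessian bound, so it cannot be paired with a viscous stress. In [HPZ] the Hessian of a transport potential is capped, which preserves the sign of the inertial terms but loses half of the gain. We use the same sign mechanism with a different potential, built from all dyadic caps at once and coupled through a Dirichlet energy. Its Hessian is large only on sets where the density is large on average. The pressure then absorbs the viscous term without loss.

## 2. A convex potential with square-integrable Hessian

In this section integrals are over $\mathbb T=\mathbb R^d/\mathbb Z^d$, and constants depend only on $d$ and $\gamma$ unless stated otherwise.

For $n\ge1$, let $\mathcal C_n$ be the set of continuous periodic $\psi$ with $I+D^2\psi\ge2^{-n}I$ in distributions. These sets are convex and increase with $n$. They are stable under maxima, addition of constants, and averaging of translates. Put
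$$\psi^c(x)=\max_{y\in\mathbb R^d}\Big\{-\tfrac12|x-y|^2-\psi(y)\Big\}.$$
Then $\frac12|x|^2+\psi^c(x)$ is the Legendre transform of $\frac12|y|^2+\psi(y)$. It is nonincreasing in $\psi$ and **jointly convex in $(x,\psi)$**. Being periodic with Hessian at least $-I$, both $\psi$ and $\psi^c$ have Lipschitz constant at most $C$.

Fix $J\ge2$. Set $a_n=n^{-2}$ for $n<J$, $a_J=1$, and $\alpha=\sum_{n\le J}a_n\le3$. For smooth $f>0$ with $\int f=1$, define
$$
G(f)=\min\Big\{\tfrac12\int|\nabla\psi_J|^2+\sum_{n=1}^Ja_n\int\big(f\psi_n^c+2\psi_J-\psi_n\big)\ :\ \psi_n\in\mathcal C_n,\ \psi_n\le\psi_J\Big\}.\tag{3}
$$
The minimum is attained. Indeed, adding a common constant does not change the functional, so we may assume $\min\psi_J=0$. Replacing $\psi_n$ by $\max(\psi_n,0)$ does not increase it. The Arzelà–Ascoli theorem and lower semicontinuity then apply.

For any minimizer, we call $\varphi=\sum_na_n\psi_n^c$ a *potential of $f$*. It satisfies $|\nabla\varphi|\le C$.

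**Lemma 4.** *If $2^J\ge\max f^{1/d}$, every potential of $f$ belongs to $W^{2,\infty}$, and $H=\alpha I+D^2\varphi$ satisfies*
$$H\ge0,\qquad\operatorname{tr}H\ge cf^{1/d},\qquad\int|H|^2\le C\Big(1+\int f^\gamma\operatorname{tr}H\Big).$$
*The constants do not depend on $J$ or $f$.*

*Proof.* Raising $\psi_n$, for $n<J$, strictly lowers the functional. Hence $\psi_n$ is the largest element of $\mathcal C_n$ below $\psi_J$. In particular $\psi_1\le\dots\le\psi_J$. Write $\varphi_n=\psi_n^c$ and $\Psi_n=\frac12|y|^2+\psi_n$.

**Step 1: an upper bound on the Laplacians.** We claim that
$$\Delta\psi_n\le\beta_n:=2\alpha-\sum_{k\ge n}a_k.\tag{4}$$
This is a variational form of the principle that convex envelopes preserve supersolutions [ALL].

For $h>0$ let $g=(1-h\Delta)^{-1}\psi_n$. This is an average of translates of $\psi_n$, so $g\in\mathcal C_n\cap C^2$. Put $\theta=\max(g-\psi_J)$. By maximality $g-\theta\le\psi_n$, so $h\Delta g=g-\psi_n\le\theta$ everywhere.

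For $k\ge n$, replace $\psi_k$ by $\max(\psi_k,g-\theta+\varepsilon)$. The new family is admissible. The function $\psi_J$ increases by $z=(g-\theta+\varepsilon-\psi_J)_+\not\equiv0$. Each $\psi_k$ with $k\ge n$ increases by at least $z$, and no $\varphi_k$ increases. The Dirichlet term changes by
$$\int\nabla g\cdot\nabla z-\tfrac12\int|\nabla z|^2\le-\int z\,\Delta g.$$
Minimality gives $\int(\beta_n-\Delta g)z\ge0$. On $\{z>0\}$ we have $h\Delta g\ge g-\psi_J>\theta-\varepsilon$. Thus $\theta-\varepsilon\le h\beta_n$. Letting $\varepsilon\to0$ gives $\Delta g\le\beta_n$, and letting $h\to0$ gives (4).

It follows that $2^{-n}I\le D^2\Psi_n\le C_0I$, with $C_0=d+6$. Hence $X_n=\mathrm{id}+\nabla\varphi_n=(\nabla\Psi_n)^{-1}$ is a bi-Lipschitz map of $\mathbb T$, and a.e.
$$H_n:=I+D^2\varphi_n=(D^2\Psi_n)^{-1}\circ X_n,\qquad C_0^{-1}I\le H_n\le2^nI.\tag{5}$$
The point $X_n(x)$ is the unique maximizer in the definition of $\varphi_n(x)$. Also $H=\sum_na_nH_n\ge0$.

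**Step 2: the lower bound on the trace.** Call $y_0$ *free for $\psi_n$* if $\nabla\Psi_n$ is differentiable at $y_0$ and $D^2\Psi_n(y_0)>2^{-n}I$. Let $\omega$ be the quadratic polynomial tangent to $\psi_n$ at such a point, with Hessian $(2^{-n}-1)I$. Then $\psi_n-\omega$ is convex and has a nondegenerate minimum, equal to zero, at $y_0$.

Consequently $z_\varepsilon=(\omega+\varepsilon-\psi_n)_+$ is supported in $B(y_0,C\sqrt\varepsilon)$, is at most $\varepsilon$, and has integral at least $c\varepsilon^{1+d/2}$. These constants may depend on $y_0$ and $\psi_n$. For small $\varepsilon$ we extend $z_\varepsilon$ periodically. Then $\psi_n+z_\varepsilon\in\mathcal C_n$, because it is the maximum of $\psi_n$ and translates of $\omega+\varepsilon$. By maximality,
$$\text{no point of }O_n:=\{\psi_n<\psi_J\}\text{ is free for }\psi_n.\tag{6}$$

If $y_0$ is free for $\psi_J$, vary $\psi_J$ to $\psi_J+tz_\varepsilon$, $0\le t\le1$. The derivative of $(\psi_J+tz_\varepsilon)^c$ at $t=0$ is $-z_\varepsilon\circ X_J$. Minimality therefore gives
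$$\int f\,(z_\varepsilon\circ X_J)\le\int(2\alpha-1-\Delta\psi_J)z_\varepsilon\le C_0\int z_\varepsilon.$$
Change variables and let $\varepsilon\to0$. We find that $(f/\det H_J)\circ X_J^{-1}\le C_0$ at each of its free Lebesgue points. Thus, almost everywhere, either $\det H_J\ge f/C_0$ or $H_J$ has the eigenvalue $2^J$. In both cases $\operatorname{tr}H\ge\operatorname{tr}H_J\ge cf^{1/d}$.

**Step 3: the size of $O_n$.** For $n<J$ put $V_n=\{\varphi_n>\varphi_J\}$. For $k>n$, replace $\psi_k$ by $\max(\psi_k-\varepsilon,\psi_n)$. This is again admissible.

Now $\psi_J$ decreases by $z=\min(\varepsilon,\psi_J-\psi_n)$, and each $\psi_k$ decreases by at most $z$. The new $\varphi_k$ is at most $\min(\varphi_k+\varepsilon,\varphi_n)$, so $\varphi_k$ increases by at most $\varepsilon\mathbf 1_{V_n}$. By (4), the Dirichlet term changes by
$$-\int\nabla\psi_n\cdot\nabla z-\tfrac12\int|\nabla z|^2\le\beta_n\int z.$$
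Minimality gives
$$0\le\Big(\beta_n-2\alpha+\sum_{k>n}a_k\Big)\int z+\alpha\varepsilon\int_{V_n}f=-a_n\int z+\alpha\varepsilon\int_{V_n}f.$$
Dividing by $\varepsilon$ and letting $\varepsilon\to0$, we obtain
$$a_n|O_n|\le\alpha\int_{V_n}f.\tag{7}$$

**Step 4: the $L^2$ bound.** If $y=X_n(x)\notin O_n$, then $\varphi_J(x)\ge-\frac12|x-y|^2-\psi_J(y)=\varphi_n(x)$. Hence $X_n(V_n)\subset O_n$. By (6), $H_n$ has the eigenvalue $2^n$ a.e. on $V_n$. Together with the lower bound in (5), this gives
$$|O_n|\ge\int_{V_n}\det H_n\ge c2^n|V_n|.$$
By (7), $\int_{V_n}f\ge ca_n2^n|V_n|$. Jensen's inequality and $\gamma>1$ now yield
$$\int f^\gamma a_n\operatorname{tr}H_n\ge a_n2^n\int_{V_n}f^\gamma\ge c(a_n2^n)^{1+\gamma}|V_n|\ge c4^n|V_n|.\tag{8}$$

Set $V_0=\mathbb T$ and $V_J=\emptyset$. The sets $V_n$ decrease. Outside $V_n$ we have $\varphi_k=\varphi_n$ for all $k\ge n$, hence $H_k=H_n$ a.e. there. So $H\le\alpha2^nI$ a.e. on $V_{n-1}\setminus V_n$, and
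$$\int|H|^2\le C\sum_{n=0}^{J-1}4^n|V_n|.$$
Summing (8) completes the proof. ∎

## 3. Proof of Theorem 3

We first treat smooth periodic fields.

**Lemma 5.** *Let $f>0$, $p$, vector fields $m,F$, and matrix fields $A=A^\top,S$ be smooth on $[t_1,t_2]\times\mathbb T$, with $\int f=1$. Assume*
$$\partial_tf+\operatorname{div}m=0,\qquad\partial_t^2f=\operatorname{div}\operatorname{div}(A-S)-\operatorname{div}F,$$
$$A\ge\frac{m\otimes m}{f}+pI,\qquad p\ge c_0f^\gamma.$$
*Put $\Lambda(t)=\int(1+\operatorname{tr}A+|S|^2+|F|)$. Then*
$$\iint pf^{1/d}\le C(d,\gamma,c_0)\Big(\sup_t\int|m|+\int_{t_1}^{t_2}\Lambda\Big).$$

*Proof.* Fix $J$ with $2^J\ge\max_{t,x}f^{1/d}$, and let $g(t)=G(f(t))$. If $\varphi$ is a potential of $f_1$, then by (3)
$$G(f_2)\le G(f_1)+\int\varphi\,(f_2-f_1).\tag{9}$$
Hence $g$ is Lipschitz, with constant at most $C\sup_t\int|m|$.

Fix $t$ and put $w=m(t)/f(t)$. For small $h$, let $f_\pm$ be the push-forward of $f(t)$ by $\mathrm{id}\pm hw$. Joint convexity gives, for any $\psi_+,\psi_-$,
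$$2\Big(\frac{\psi_++\psi_-}2\Big)^c(x)\le\psi_+^c(x+hw)+\psi_-^c(x-hw)+h^2|w|^2.$$
The remaining terms and the constraints in (3) are convex. Averaging minimizers for $f_+$ and $f_-$ therefore shows that
$$G(f_+)+G(f_-)-2g(t)\ge-\alpha h^2\int f|w|^2\ge-\alpha h^2\Lambda(t).\tag{10}$$

Let $\mathcal N=\operatorname{div}\operatorname{div}(A-S-m\otimes m/f)-\operatorname{div}F$. Taylor expansion gives, uniformly in $(t,x)$,
$$f(t\pm h)-f_\pm=\tfrac12h^2\mathcal N(t\pm h)+O(h^3).$$
Let $\varphi_\pm$ be potentials of $f(t\pm h)$ with mean zero. They are uniformly bounded, so (9) gives
$$g(t\pm h)-G(f_\pm)\ge\tfrac12h^2\int\varphi_\pm\,\mathcal N(t\pm h)-O(h^3).\tag{11}$$

At any time, and for any potential $\varphi$ of $f$ at that time, Lemma 4 and Young's inequality give $\int|S||H|\le\frac12\int p\operatorname{tr}H+C\Lambda$. Therefore
$$
\begin{aligned}
\int\varphi\,\mathcal N&=\int(H-\alpha I):\Big(A-\frac{m\otimes m}f-S\Big)+\int F\cdot\nabla\varphi\\
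&\ge\tfrac12\int p\operatorname{tr}H-C\Lambda\ \ge\ c\int pf^{1/d}-C\Lambda.
\end{aligned}
$$
Combining this with (10) and (11),
$$\frac{g(t+h)+g(t-h)-2g(t)}{h^2}\ge c\int(pf^{1/d})(t)-C\Lambda(t)-O(h).$$
The integral of the left side over $[t_1+h,t_2-h]$ is at most $2\operatorname{Lip}g$. Let $h\to0$. ∎

*Proof of Theorem 3.* Let $L=10d$. By covering $K$ and dilating $t$ and $x$ by a common factor, we may assume $K=\overline B_1$ and $\mathcal O\supset B_{L+2}$.

Mollify in $(t,x)$, and work on a compact subinterval of $(0,T)$. Denote the mollifications of $R,Ru,Ru\otimes u,p,S$ by $R,m,A_0,p,S$. The equations are linear in these fields and persist, as do the corresponding bounds. So do $p\ge c_0R^\gamma$, by Jensen's inequality, and
$$s^2R+2s\,v\cdot m+v\cdot A_0v\ge0\qquad(s\in\mathbb R,\ v\in\mathbb R^d).\tag{12}$$
By Fatou's lemma, it suffices to prove a uniform estimate for these smooth fields.

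Choose a smooth $\ell$ with $\ell=0$ on $B_2$, $\ell=1$ outside $B_L$, and $|\nabla\ell|\le1/(2\sqrt d)$. Choose $\chi\in C_c^\infty(B_{L+1};[0,1])$ equal to $1$ on $B_L$. For $z\in[0,1]^d$, the map $\Theta_z(x)=x+\ell(x)z$ is a diffeomorphism. Its derivative $D_z$ satisfies $|D_z-I|\le1/2$. For $g=g(x,z)$ define a periodic function $\mathcal Mg$ by
$$\int_{\mathbb T}\phi\,\mathcal Mg=\int_{[0,1]^d}\int_{\mathbb R^d}\chi(x)g(x,z)\,\phi(\Theta_z(x))\,dx\,dz.$$
The operator $\mathcal M$ is positive, preserves smoothness, and is bounded on every $L^q$. Since $\mathcal M1\le C$, we have $(\mathcal MR)^\gamma\le C\mathcal M(R^\gamma)$. Also $\mathcal Mg\ge g$ on $B_1$ whenever $g=g(x)\ge0$.

For smooth periodic $\phi$, the function
$$\tilde\phi(x)=\int_{[0,1]^d}\phi(\Theta_z(x))\,dz-\int_{\mathbb T}\phi$$
vanishes outside $B_L$. Put $f=\mathcal MR+E+1-\int\chi R$. Then $f\ge\mathcal MR+1$ and
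$$\int_{\mathbb T}f\phi=\int R\tilde\phi+(E+1)\int_{\mathbb T}\phi.$$
The first two time derivatives of this expression are $\int m\cdot\nabla\tilde\phi$ and $\int(A_0+pI-S):D^2\tilde\phi$. By the chain rule, $f$ satisfies the two equations of Lemma 5 with
$$\hat m=\mathcal M(D_zm),\qquad\hat A=I+\mathcal M\big(D_z(A_0+pI)D_z^\top\big),$$
$$\hat S=\mathcal M(D_zSD_z^\top),\qquad\hat F=\mathcal M\big([(A_0+pI-S):D^2\ell]\,z\big).$$

Put $\hat p=1+\frac14\mathcal Mp$, so that $\hat p\ge cf^\gamma$. Apply $\mathcal M$ to (12) with $D_z^\top v$ in place of $v$. Since $f\ge\mathcal MR$ and $D_zD_z^\top\ge\frac14I$, this gives $\hat A\ge\hat m\otimes\hat m/f+\hat pI$.

After division by $E+1$, Lemma 5 gives $\iint\hat pf^{1/d}\le C$. On $B_1$ we have $\hat p\ge p/4$ and $f\ge R$, which proves the theorem. ∎

## 4. Approximate solutions and their weak limit

From now on $d=3$ and $\kappa=2\mu+\lambda>0$. Put
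$$Z=R\ \text{ in case (A)},\qquad Z=\rho_1+\dots+\rho_{N-1}\ \text{ in case (B)}.$$
In both cases $Z\le R$ and $Z^{5/3}\le C(1+P(\rho))$.

### 4.1 Renormalization

Write $\mathcal L_uv=\partial_tv+\operatorname{div}(vu)$ and $F^\flat(Y)=F(Y)-Y\cdot\nabla F(Y)$. We use the DiPerna–Lions chain rule [DL]. If $u\in L^2_tH^1_{\rm loc}$, $Y\in L^2_{\rm loc}$ is vector valued, and $\mathcal L_uY\in L^1_{\rm loc}$, then
$$\mathcal L_uF(Y)=F^\flat(Y)\operatorname{div}u+\nabla F(Y)\cdot\mathcal L_uY\tag{13}$$
for every $F\in C^1$ with bounded gradient.

Call $b$ *admissible* if it is continuous on $[0,\infty)^N$, is $C^1$ away from $0$, satisfies $\xi\cdot\nabla b\to0$ at $0$, and obeys $|b|+|b^\flat|\le C(1+r)$. Call it *tame* if, in addition, $b$ and $b^\flat$ are bounded.

Fix $\zeta_j\in C_c^\infty((0,\infty);[0,1])$ with $\zeta_j=1$ on $[1/j,j]$ and $|r\zeta_j'(r)|\le C$. Apply (13) to $(b-b(0))\zeta_j(r)$ and let $j\to\infty$. This shows that nonnegative $L^2$ solutions of the continuity equations satisfy
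$$\mathcal L_ub(\rho)=b^\flat(\rho)\operatorname{div}u\tag{14}$$
for all admissible $b$.

We extend solutions by zero outside $\Omega$. For $-1<t<0$ we extend them by their initial densities and $u=0$. For $L^2$ weak solutions, (14) then holds on $(-1,T)\times\mathbb R^3$. In particular, $\int b(\rho)$ is conserved if $b$ is admissible and homogeneous of degree one.

### 4.2 Approximation

We use the following special case of [NP] (Theorem 1 there, and its multi-species version in the last section).

> Let $\Pi=\delta r^\Gamma+\pi$, where $\delta>0$, $\Gamma\ge5$ and $0\le\pi\in C_c^\infty(\mathbb R^N\setminus\{0\})$. Let all $\rho_{0,i}$ lie between two positive constants, and let $m_0\in L^2$. Then (1) with pressure $\Pi$ has a weak solution. Its densities belong to $L^\infty(0,T;L^\Gamma)$ and are mutually comparable.

The growth and derivative hypotheses of [NP] are immediate for $\Pi$. Their monotone decomposition holds with a remainder equal to a large multiple of $\rho_1$, cut off at a large density. Their energy differs from $U_\Pi$ by a function homogeneous of degree one, whose integral is conserved. Hence (2) holds with $U_\Pi$.

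Fix $\Gamma\ge5$ larger than $\gamma$ and all $\gamma_i$. Given $\delta\in(0,1)$, cut off $P$ within the region of large $r$ where $P\le\delta r^\Gamma$. Approximate the result uniformly on $\mathcal K$, within $\delta$, by a function $\pi$ as above. The resulting pressure satisfies, on $\mathcal K$,
$$\max(P-\delta,\ \delta r^\Gamma)\le\Pi_\delta\le P+\delta(1+r^\Gamma).$$
It follows that $|U_{\Pi_\delta}-U_P|\le C\delta(1+r^\Gamma)$. Keeping only the part $[r/2,r]$ of the integral defining $U_{\Pi_\delta}$ when $r\ge2$ gives $\Pi_\delta\le C(U_{\Pi_\delta}+C)$. Moreover, $U_P$ is continuous and $|U_P|\le C(1+W)$.

Choose $\xi_*\in\mathcal K$ with positive components, and set
$$\rho_0^n=\rho_0\mathbf 1_{\{R_0\le n\}}+\xi_*/n,\qquad m_0^n=\sqrt{R_0^n}\,v_0,\qquad\delta_n=n^{-\Gamma-1}.$$
The data converge in $L^1$, and their energies converge to the right side of (2). Let $(\rho^n,u_n)$ be the corresponding solutions, and put $p_n=\Pi_{\delta_n}(\rho^n)$ and $m_n=R_nu_n$. Conservation of $\int\operatorname{dist}(\rho^n,\mathcal K)^2/R_n$ gives $\rho^n\in\mathcal K$.

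The energy inequality, followed by Theorem 3 with $p=p_n+C$, yields
$$\operatorname*{ess\,sup}_t\int_\Omega\big(R_n|u_n|^2+p_n+W(\rho^n)\big)+\int_Q|\nabla u_n|^2\le C,\qquad\int_0^T\!\!\int_Kp_nR_n^{1/3}\le C_K.\tag{15}$$
Thus, on $(0,T)\times K$ for each compact $K\subset\Omega$:

- $Z_n$ is bounded in $L^2$;
- $R_n$ is bounded in $L^q$, where $q=\gamma+1/3>3/2$;
- $p_n$ is equi-integrable, and $p_n-P(\rho^n)\to0$ in $L^1$.

### 4.3 The weak limit

By (15) and the equations, along a subsequence,
$$\rho^n\to\rho\ \text{ in }C_w([0,T];L^\gamma),\qquad m_n\to m\ \text{ in }C_w([0,T];L^{2\gamma/(\gamma+1)}),\qquad u_n\rightharpoonup u\ \text{ in }L^2H_0^1.$$
We may assume that $\rho^n$ generates a Young measure $\nu_{t,x}$ on $\mathcal K$. We write $\langle b\rangle$, $\operatorname{Var}$ and $\operatorname{Cov}$ for means, variances and covariances under $\nu$. For $t<0$ it is a Dirac mass. Locally in $\Omega$, $p_n\rightharpoonup\langle P\rangle$ in $L^1$, and $\langle P\rangle\in L^1(Q)$.

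We need the following fact for bounded open $\mathcal O\subset\mathbb R^3$.

**(C)** *If $g_n$ is bounded in $L^3(0,T;L^a(\mathcal O))$ with $a>6/5$, and $g_n(t)\to g(t)$ in distributions for a.e. $t$, then $g_n\to g$ in $L^2(0,T;H^{-1}(\mathcal O))$.*

Indeed, the embedding $L^a\subset H^{-1}$ is compact. So for each $\varepsilon$ there are finitely many test functions $\phi_j$ with $\|g\|_{H^{-1}}\le\varepsilon\|g\|_a+\sum_j|\int g\phi_j|$. Now apply Vitali's theorem in time.

Both $R_n$ and $m_n$ are products of $\sqrt{R_n}$ with a sequence bounded in $L^\infty L^2$. They are therefore bounded in $L^{2q}(0,T;L^{2q/(q+1)}(K))$, where $2q>3$ and $2q/(q+1)>6/5$. By (C), $\rho^n$ and $m_n$ converge in $L^2H^{-1}_{\rm loc}$.

Hence $\rho_i^nu_n\to\rho_iu$, $m=Ru$, and $m_n\otimes u_n\to Ru\otimes u$ in distributions. The first convergence also holds weakly in $L^1(Q)$, by (15). So $(\rho,u)$ solves (1) with $\langle P\rangle$ in place of $P(\rho)$. From now on $\mathcal L=\mathcal L_u$.

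### 4.4 No flux through the boundary

The $L^2$ bound on $Z$ is only interior. The next lemma replaces a global bound.

**Lemma 6.** *Suppose that $0\le v\le C(1+Z)$, that $v=0$ for $t<0$, and that $\mathcal Lv\le g$ in distributions on $(-1,T)\times\Omega$, with $0\le g\in L^1$. Then $\int_\Omega v(t)\le\|g\|_{L^1}$ for a.e. $t$.*

*Proof.* Let $d_\Omega$ be the distance to $\partial\Omega$, and let $\mathbf n\in C^1(\overline\Omega)$ equal $\nabla d_\Omega$ near $\partial\Omega$. Put $Q_\varepsilon=Q\cap\{d_\Omega<\varepsilon\}$.

Test the $n$th momentum equation with $\min(d_\Omega/\varepsilon,1)\mathbf n$. This field is Lipschitz and vanishes on $\partial\Omega$, so it is allowed by approximation. Its gradient is $\varepsilon^{-1}\mathbf 1_{\{d_\Omega<\varepsilon\}}\mathbf n\otimes\mathbf n+O(1)$. Therefore
$$\int_{Q_\varepsilon}\big(p_n+R_n(u_n\cdot\mathbf n)^2\big)\le C\varepsilon+C\int_{Q_\varepsilon}|\nabla u_n|\le C\sqrt\varepsilon.$$
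By convexity and $Z\le R$, the limit satisfies
$$\int_{Q_\varepsilon}\big(Z^{5/3}+Z(u\cdot\mathbf n)^2\big)\le C\sqrt\varepsilon.$$

Put $k=M\varepsilon^{-3/2}$. Where $Z>k$, use $Z|u\cdot\mathbf n|\le k^{-1/3}(Z^{5/3}+Z(u\cdot\mathbf n)^2)$. Where $Z\le k$, use $Z^2\le k^{1/3}Z^{5/3}$ and the Cauchy–Schwarz inequality. This gives
$$\frac1\varepsilon\int_{Q_\varepsilon}(1+Z)|u\cdot\mathbf n|\le CM^{-1/3}+C(1+M^{1/6})\|u/d_\Omega\|_{L^2(Q_\varepsilon)}.$$
By Hardy's inequality $u/d_\Omega\in L^2(Q)$. Letting $\varepsilon\to0$ and then $M\to\infty$ shows that the left side tends to zero.

Finally, test $\mathcal Lv\le g$ with $\eta(d_\Omega/\varepsilon)$, where $0\le\eta\le1$ vanishes near $0$ and equals $1$ on $[1,\infty)$, and let $\varepsilon\to0$. ∎

### 4.5 The effective viscous flux

Define
$$\vartheta(t,x,\xi)=\operatorname{div}u+\kappa^{-1}\big(P(\xi)-\langle P\rangle\big).$$

**Lemma 7.** *For every bounded continuous $b$, $b(\rho^n)\operatorname{div}u_n\rightharpoonup\langle b\vartheta\rangle$ in $L^2(Q)$. Moreover, $\operatorname{Var}P\in L^1(Q)$.*

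*Proof.* This is the argument of Lions and Feireisl [L, F]. We check that it applies with our exponents.

Let first $b\in C_c^1(\mathbb R^N)$, and put $b_n=b(\rho^n)-b(0)$. By (14), $g_n=\mathcal L_{u_n}b_n$ is bounded in $L^2$. Hence $b_n$ converges in $C_w([0,T];L^s)$ for all $s<\infty$, to a limit $\bar b$, and by (C) $g_n\rightharpoonup\mathcal L\bar b$. Also $w_n=\nabla\Delta^{-1}b_n$ converges uniformly on $\overline Q$.

Test the momentum equation with $\chi w_n$, where $\chi\in C_c^\infty(Q)$. Write the viscous term as $\kappa\nabla\operatorname{div}u_n-\mu\operatorname{curl}\operatorname{curl}u_n$. With $\mathcal R_{ij}=\partial_i\partial_j\Delta^{-1}$ and summation over $i,j$, we get
$$\int_Q\chi(p_n-\kappa\operatorname{div}u_n)b_n=\int_Qu_n^j\big(b_n\mathcal R_{ij}[\chi m_n^i]-\chi m_n^i\mathcal R_{ij}[b_n]\big)-\int_Q\chi m_n\cdot\nabla\Delta^{-1}g_n+I_n.$$
Each term of $I_n$ is the integral of $w_n$ times a derivative of $\chi$ times one of $m_n$, $m_n\otimes u_n$, $p_n$, $\nabla u_n$. The same identity holds for the limit equation. These tests are justified by mollification and the bounds in §4.3.

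The terms $I_n$ converge because $w_n$ converges uniformly. The middle term converges because $\chi m_n$ converges in $L^2H^{-1}$.

For the first term we use the commutator lemma [FN, Theorem 10.27]. It states that $U\mathcal R_{ij}V-V\mathcal R_{ij}U$ is sequentially weakly continuous for $(U,V)\in L^{s_1}\times L^{s_2}$ when $1/s_1+1/s_2<1$. So the bracket converges in distributions at each time. It is bounded in $L^3L^a$ for some $a>6/5$, so by (C) it converges in $L^2H^{-1}(\Omega)$.

Comparing the two identities proves the first claim for $b\in C_c^1$. Bounded, locally uniform approximation extends it to all bounded continuous $b$.

Now take $b=\min(P,k)$. Both $b$ and $P-b$ are nondecreasing functions of $P$, so
$$\int_Q\operatorname{Var}b\le\int_Q\operatorname{Cov}(b,P)=\kappa\lim_n\int_Q\big(b(\rho^n)-\langle b\rangle\big)\operatorname{div}u_n\le C\Big(\int_Q\operatorname{Var}b\Big)^{1/2}.$$
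Let $k\to\infty$ and use Fatou's lemma. ∎

Passing to the limit in (14), we obtain, for tame $b$,
$$\mathcal L\langle b\rangle=\langle b^\flat\vartheta\rangle\qquad\text{on }(-1,T)\times\Omega.\tag{16}$$
Equations of this type for Young measures are used in [BH]. The variance bound is a form of Feireisl's oscillation estimate [F]; related variance bounds appear in [Y] and [LZ].

## 5. Strong convergence and proof of Theorem 1

We show that $\nu$ is a Dirac mass almost everywhere.

### Step 1. The means are renormalized

Let $\mathcal E_M$ be the set of $(t,x)$ where $\nu_{t,x}(\{r\le M\})\ge1/2$. On this set $\langle P\rangle\le C_M+(2\operatorname{Var}P)^{1/2}$. Since $r\le C(1+P)$, it follows that $\langle r^2\rangle\le C_M(1+\operatorname{Var}P)$ there. By Lemma 7 and the Cauchy–Schwarz inequality,
$$\langle r|\vartheta|\rangle\in L^1(\mathcal E_M).\tag{17}$$

Put $h(\xi)=(\xi,|\xi|)$, with the Euclidean norm, and $Y=\langle h\rangle$. The components of $h_k=kh/(k+r)$ are tame. Moreover $h_k^\flat=krh/(k+r)^2$ is bounded by $Cr$ and tends to zero pointwise. For $F\in C_c^1(\mathbb R^{N+1})$ and $Y_k=\langle h_k\rangle$, (13) and (16) give
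$$\mathcal LF(Y_k)=F^\flat(Y_k)\operatorname{div}u+\nabla F(Y_k)\cdot\langle h_k^\flat\vartheta\rangle.$$
Where $\nabla F(Y_k)\ne0$, we have $\langle kr/(k+r)\rangle\le M$ for some $M=M(F)$. For $k\ge4M$, Markov's inequality places such points in $\mathcal E_{4M}$. By (17) and dominated convergence,
$$\mathcal LF(Y)=F^\flat(Y)\operatorname{div}u.\tag{18}$$
The cutoff argument of §4.1 then shows that the limit $\rho$ satisfies (14) on $(-1,T)\times\Omega$ for every tame $b$.

### Step 2. The composition does not oscillate

This step adapts the variable reduction of [VWY]. Let $e=\langle|\xi|\rangle-|\rho|$. Then $0\le e\le Z$. In case (B) the upper bound follows from $|\xi|\le\xi_N+\sum_{i<N}\xi_i$ and $|\rho|\ge\rho_N$.

On the cone in which $Y$ takes values, $e\,\zeta_j(R)$ agrees with a $C_c^1$ function of $Y$. Hence (18) gives
$$\mathcal L\big(e\,\zeta_j(R)\big)=-eR\zeta_j'(R)\operatorname{div}u.$$
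Since $Z\operatorname{div}u\in L^1_{\rm loc}$, we may let $j\to\infty$ and obtain $\mathcal Le=0$. Lemma 6 gives $e=0$.

By the equality case of the triangle inequality, $\nu$ is carried by the ray through $s=\rho/R$ wherever $R>0$. Where $R=0$, we have $\nu=\delta_0$.

### Step 3. There are no oscillations where $Z>0$

Take $b(r)=1/(1+r)$. Then $\sigma(r):=b^\flat=1-r^2/(1+r)^2$ is decreasing. The defect
$$v=\langle b\rangle-b(R)=\frac1{(1+R)^2}\Big\langle\frac{(r-R)^2}{1+r}\Big\rangle\in[0,1]$$
vanishes exactly where $\nu$ is a Dirac mass, by Step 2. From (14) and (16),
$$
\mathcal Lv=\langle\sigma-\sigma(R)\rangle\Big(\operatorname{div}u+\frac{P(\rho)-\langle P\rangle}\kappa\Big)+\frac1\kappa\big\langle(\sigma-\sigma(R))(P-P(\rho))\big\rangle.\tag{19}
$$

Fix $j$, and choose $k$ with $\operatorname{supp}\zeta_j\subset[1/k,k]$. Let $\Sigma=\{s\in\mathcal K:r(s)=1\}$. By (P1) there is $k'>2k$ such that $P(rs)\ge P(Rs)$ whenever $s\in\Sigma$, $R\le k$ and $r\ge k'$. Let $\Sigma_L$ be the set of $s\in\Sigma$ for which $P(ts)+Lt$ is nondecreasing on $[1/k',k']$. These sets are closed, and by (P2) they increase to $\Sigma$ as $L\to\infty$.

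For $R\in[1/k,k]$, $s\in\Sigma_L$ and all $r\ge0$, we claim that
$$(\sigma(r)-\sigma(R))\big(P(rs)-P(Rs)\big)\le C_{j,L}\frac{(r-R)^2}{1+r}.$$
For $r\ge k'$ the left side is nonpositive. For $r\in[1/k',k']$ the claim follows from the definition of $\Sigma_L$. For $r<1/k'$ the left side is bounded and $|r-R|\ge1/(2k)$.

The Taylor remainder $|\sigma(r)-\sigma(R)-\sigma'(R)(r-R)|$ obeys the same bound, so $|\langle\sigma-\sigma(R)\rangle|\le C_jv$. Thus (19) gives
$$\mathcal Lv\le C_{j,L}\,a\,v\quad\text{a.e. on }\{1/k\le R\le k,\ s\in\Sigma_L\},\qquad a=1+|\operatorname{div}u|+\langle P\rangle\in L^1.\tag{20}$$

Put $\eta=Z\zeta_j(R)\mathbf 1_{\Sigma_L}(s)$. Approximate the indicator boundedly and pointwise by smooth functions of $s$. Then (18) gives
$$\mathcal L\eta=-ZR\zeta_j'(R)\mathbf 1_{\Sigma_L}(s)\operatorname{div}u.$$
Apply (13) to the bounded pair $(\eta,v)$, and use (20):
$$\mathcal L\Big(\frac{\eta v}{v+\varepsilon}\Big)\le Z\,|R\zeta_j'(R)\operatorname{div}u|+C_{j,L}\,a\,\frac{\varepsilon v}{(v+\varepsilon)^2}.$$
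The last term tends to zero in $L^1$ as $\varepsilon\to0$, by dominated convergence. Next let $L\to\infty$, and then $j\to\infty$, using $Z\operatorname{div}u\in L^1_{\rm loc}$ again. We obtain
$$\mathcal L\big(Z\mathbf 1_{\{v>0\}}\big)\le0.$$
Lemma 6 gives $v=0$ a.e. on $\{Z>0\}$. In case (A), $\nu$ is therefore a Dirac mass a.e.

### Step 4. The pure phase in case (B)

Here we follow Feireisl's truncation argument [F]. At almost every point, $\nu$ is either a Dirac mass or, where $Z=0$, carried by the $\xi_N$-axis. The assumptions on $P_N$ therefore give
$$\operatorname{Var}r\le C(1+\operatorname{Var}P)\in L^1(Q),\qquad\operatorname{Cov}(\tau_k,P)\ge0,\qquad\text{where }\tau_k(r)=\frac{kr}{k+r}.$$

The function $b_k(r)=r\log\frac r{k+r}$ is tame, with $b_k^\flat=-\tau_k$. Its second derivative $k^2/(r(k+r)^2)$ is positive and increases with $k$. Hence the bounded defects $v_k=\langle b_k\rangle-b_k(R)$ satisfy $0\le v_1\le v_k$. By (14) and (16),
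$$\mathcal Lv_k=\big(\tau_k(R)-\langle\tau_k\rangle\big)\operatorname{div}u-\kappa^{-1}\operatorname{Cov}(\tau_k,P).$$
Lemma 6 yields, for a.e. $t$,
$$\int_\Omega v_1(t)\le\int_Q|\tau_k(R)-\langle\tau_k\rangle|\,|\operatorname{div}u|.$$
The first factor tends to zero pointwise and is bounded by $(\operatorname{Var}r)^{1/2}\in L^2(Q)$. Hence $v_1=0$. Since $b_1$ is strictly convex, $\nu$ is a Dirac mass a.e.

### Conclusion

In both cases $\rho^n\to\rho$ in $L^1(Q)$, and a.e. along a subsequence. Thus $\langle P\rangle=P(\rho)$, and $(\rho,u)$ solves (1).

The functions $U_{\Pi_{\delta_n}}$ are uniformly bounded below and converge to $U_P$ locally uniformly on $\mathcal K$. Fatou's lemma, together with weak lower semicontinuity of the kinetic energy and the dissipation, gives (2). The bounds (15) pass to the limit in the same way. This proves Theorem 1. ∎
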